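# Toroidal three-manifolds with small first homology have irreducible SU(2)-representations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the fundamental group of a closed toroidal three-manifold has an irreducible $SU(2)$-representation in three cases: its first homology has prime order less than 37, has order less than 20 and different from 12, 15 and 18, or is an elementary abelian 2-group. The conclusion fails for the orders 20 and 37. The proof combines holonomy perturbations, Bhat's surgery triangle, and a Casson-type count in the pillowcase.

## 1. Introduction

A closed three-manifold is *$SU(2)$-abelian* if its fundamental group has no irreducible $SU(2)$-representation. (All three-manifolds here are connected and oriented.) Lens spaces are the basic examples, and Problem 3.105(A) of Kirby's list asks whether $S^3$ is the only example among integer homology spheres. Building on Zentner's work on splicings [Z], Lidman, Pinzón-Caicedo and Zentner [LPZ] proved that an $SU(2)$-abelian integer homology sphere cannot be *toroidal*, that is, cannot contain an incompressible torus. Baldwin and Sivek [BS2] gave a second proof.

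Some condition on homology is necessary, since Motegi [M] constructed toroidal $SU(2)$-abelian manifolds. This raises the question of how large their first homology must be.

**Conjecture 1** ([BS2]). *A toroidal rational homology sphere with $|H_1|<5$ is not $SU(2)$-abelian.*

Ghosh, Sivek and Zentner [GSZ] found irreducible $SL_2(\mathbb C)$-representations when $H_1$ is 2-torsion or 3-torsion. They note that their method leaves the $SU(2)$ statement open for 2-torsion. Bascapè [Ba] classified the $SU(2)$-abelian manifolds in a family of graph manifolds. The recent preprint [SH] identifies the framed instanton and Heegaard Floer homologies of rational homology spheres, which brings the rank bounds of [HRW] to bear on Conjecture 1. Rank bounds alone already fail at order five, where toroidal L-spaces exist. Our proof uses neither [SH] nor [HRW].

**Theorem 1.1.** *Let $Y$ be a closed toroidal three-manifold, and suppose that one of the following holds:*

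1. *$|H_1(Y)|$ is a prime less than $37$;*
2. *$|H_1(Y)|<20$ and $|H_1(Y)|\neq12,15,18$;*
3. *$H_1(Y)\cong(\mathbb Z/2)^r$ for some $r$.*

*Then $\pi_1(Y)$ has an irreducible $SU(2)$-representation.*

There are toroidal $SU(2)$-abelian manifolds with $|H_1|=37$ and with $|H_1|=20$ (Section 6). So the least prime order that occurs is exactly 37, and the least order is one of 12, 15, 18, 20. We expect it to be 20, but we do not prove this.

As in [LPZ], we cut $Y$ along the torus and compare the images of the two sides in the pillowcase. The abelian representations divide the pillowcase into squares. If $Y$ is $SU(2)$-abelian, no square is crossed by irreducible representations from both sides. An uncrossed square leaves room for a holonomy perturbation which forces the Alexander polynomial to resemble that of an L-space knot. A Casson-type count then shows that many squares are crossed, and for small homology there are too few squares available.

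**Corollary 1.2.** *If $Y$ is closed, $|H_1(Y)|$ is a prime less than $37$, and $Y$ is not a lens space, then $\pi_1(Y)$ has an irreducible $SL_2(\mathbb C)$-representation.*

*Proof.* By [Z, Theorem 9.4] we may assume that $Y$ has no nontrivial homology sphere summand, so it is prime. If $Y$ is hyperbolic, lift its holonomy. If it is toroidal, use Theorem 1.1. Otherwise it is Seifert fibered, by geometrization. By [SZ], an $SU(2)$-abelian Seifert fibered rational homology sphere is a lens space or $\mathbb{RP}^3\#\mathbb{RP}^3$, or has base $S^2(2,4,4)$ or $S^2(3,3,3)$. Only the lens spaces have cyclic first homology. ∎

The primes 2 and 3 are treated in [GSZ], where it is also noted that Motegi's construction gives a counterexample at 37.

**Outline.** Section 2 collects the formal Floer theory. Section 3 develops the pillowcase arguments, and Section 4 proves Theorem 1.1. Three technical propositions stated in Section 3 are proved in Section 5. Section 6 discusses sharpness.

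## 2. Instanton Floer homology of dual knots

Call an abelian group *small* if it satisfies one of the conditions of Theorem 1.1. Subquotients of small groups are small.

Let $M$ be compact with torus boundary and $b_1(M)=1$. Write $G$ for the torsion subgroup of $H_1(M)$, $\lambda$ for the rational longitude, $d$ for its order in $G$, and $\mu$ for a slope with $|\mu\cdot\lambda|=1$. Let $K_s$ be the core of the Dehn filling $M(s)$. We call $M$:

- a *knot manifold* if it is irreducible with incompressible boundary;
- *elementary* if $d=1$ and $2G=0$;
- a *homology solid torus* if it is a knot manifold with $G=0$.

If $M$ is elementary, its Turaev torsion satisfies $(1-t)\tau(M)=\sum_{c\in G}P_c(t)\,c$, where $t=[\mu]$. The $P_c$ are the Euler characteristics of the knot Floer homology of $K_\mu$ in the $\mathrm{Spin}^c$ structures of $M(\mu)$. These structures are all self-conjugate. Hence $P_c(1)=1$ and $P_c(t)=P_c(t^{-1})$, and the $P_c$ multiply under connected sum of knots [OS]. The Alexander polynomial is $\Delta=\sum P_c$. The degree of a symmetric polynomial means its top exponent.

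We take $I^\#$ with coefficients in $\mathbb F_2$ and $KHI$ with coefficients in $\mathbb C$. A knot $K$ in a rational homology sphere $Z$ has $\dim KHI(Z,K)\ge\dim I^\#(Z;\mathbb C)\ge|H_1(Z)|$ [LY1]. It is *Floer simple* if $\dim KHI(Z,K)=|H_1(Z)|$.

**Proposition 2.1.** *Let $K$ be a framed knot in a closed three-manifold $Z$.*

1. *$\dim I^\#(Z,K)\le\dim I^\#(Z_{-1}(K))+\dim I^\#(Z_1(K))$.*
2. *$2\dim KHI(Z,K)\le\dim I^\#(Z,K)$.*
3. *If the exterior of $K$ is a knot manifold, then $KHI(Z,K)\ne0$.*
4. *If $K$ is nullhomologous and Floer simple, then it bounds a disk.*

*Now let $K=K_s$, where $M$ is elementary and $n=|s\cdot\lambda|>0$. Put $[n]=1+t+\dots+t^{n-1}$.*

5. *$\dim KHI$ is at least the sum of the absolute values of the coefficients of all the polynomials $[n]P_c$.*
6. *If $M$ is a knot manifold of Seifert genus $g$, then $KHI$ has a $\mathbb Z$-grading with Euler characteristic $[n]\Delta$, up to a unit. Its extreme nonzero summands lie $2g+n-1$ apart. If they are one-dimensional, then $M$ fibers over the circle.*

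*Proof.* Part (1) follows from Bhat's exact triangle [Bh, Theorem 1.1]. Part (2) combines $\dim I^\#=2\dim I^\natural$ over $\mathbb F_2$ [KM3] with $I^\natural\cong KHI$ over $\mathbb C$ [KM2, Proposition 1.4]. Part (3) is the nonvanishing theorem for taut sutured manifolds [KM1]. Parts (4) and (5) are proved in [LY2]. For (6), see [LY1, LY2]. The extreme summands are the sutured instanton homology of the complement of a minimal genus Seifert surface, and that group detects products [KM1]. ∎

Using (1) and (2) together to produce Floer simple knots is an idea of Li and Ye [LY3].

Call a symmetric Laurent polynomial $P$ with $P(1)=1$ *$n$-positive* if $[n]P$ has nonnegative coefficients. The next lemma has a Heegaard Floer counterpart in [RR].

**Lemma 2.2.** *Let $M$ be elementary and $K_s$ Floer simple, with $n=|s\cdot\lambda|$. Then every $P_c$ is $n$-positive. If $M$ is a knot manifold, the largest degree of the $P_c$ is its genus $g\geq1$. If $M$ is a homology solid torus and $g=1$, then $M$ is a trefoil exterior.*

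*Proof.* The coefficients of the $[n]P_c$ add up to $n|G|=\dim KHI$, so by (5) none is negative. Each graded summand in (6) then has dimension equal to its Euler characteristic, which gives the degree. In the last case, the extreme coefficients of $[n]\Delta$ are 1, as explained below. So $M$ is a punctured torus bundle with $\Delta=t-1+t^{-1}$. Its monodromy has trace 1, so it is a trefoil exterior. ∎

Suppose $P$ is $n$-positive of degree $g\ge1$. Since $[n]P\equiv[n]$ modulo $t^n-1$, the polynomial $[n]P$ is a sum of $n$ monomials with distinct exponents modulo $n$. Thus $t^gP/(1-t)=\sum_{j\in S}t^j$ for a set $S$ with $0\in S$ and $S+n\subset S$. By symmetry, exactly one of $j$ and $2g-1-j$ lies in $S$. It follows that $n\ne2g-1$, and that for some $D\subset\{1,\dots,g\}$ containing $g$,

$$P=1+\sum_{k\in D}(t^k-t^{k-1}-t^{1-k}+t^{-k}),\qquad \tfrac12P''(1)=\sum_{k\in D}(2k-1)\ge2g-1.\tag{2.1}$$

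Call a rational homology sphere $Z$ *nondegenerate* if $H^1(Z;\mathbb C_\chi)=0$ whenever $\chi$ is the square of a character $H_1(Z)\to U(1)$. We regard $SU(2)$ as the unit quaternions, and call a representation *diagonal* if it takes values in $U(1)=\{e^{i\phi}\}$.

**Lemma 2.3.** *Let $Z$ be $SU(2)$-abelian with small first homology. Then $\dim H^1(Z;\mathbb C_\chi)\le1$ for all such $\chi$. Moreover, $Z$ is nondegenerate unless $H_1(Z)$ is $(\mathbb Z/3)^2$ or $\mathbb Z/2\oplus\mathbb Z/8$.*

*Proof.* Write $\chi=\xi^2\neq1$. If $\chi$ has order two, a real cocycle $c$ that is not a coboundary gives irreducible representations $\gamma\mapsto e^{\epsilon c(\gamma)\mathbf j}\xi(\gamma)$. So $H^1=0$ in this case.

Otherwise, smallness implies that $\chi$ has order $\ell^k>2$ for a prime $\ell$. Reducing the cocycle equations modulo the prime above $\ell$ gives $\dim H^1(Z;\mathbb C_\chi)\le\dim H^1(Z;\mathbb F_\ell)-1$. If $\ell=2$, then $H_1(Z)$ has an element of order 8. So the right side is 1 for the two groups named, and 0 otherwise. ∎

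## 3. Crossing the pillowcase

### 3.1. The pillowcase

Let $T=\partial M$, $V=H^1(T;\mathbb R)$ and $\Lambda=H^1(T;\mathbb Z)$. A point $v\in V$ defines the representation $\gamma\mapsto e^{\pi iv(\gamma)}$ of $\pi_1(T)$. The pillowcase is the quotient of the torus $V/2\Lambda$ by $v\mapsto-v$.

Let $X\subset V$ be the set of points whose representation extends over $M$. Let $I$ and $A$ be the subsets admitting an irreducible and an abelian extension, respectively. Their images in $V/2\Lambda$ are semialgebraic, and $X$ is closed. In the coordinates $\theta=v(\mu)$ and $y=v(\lambda)$, we have $A=\{dy\in2\mathbb Z\}$.

These sets are invariant under $-1$ and $2\Lambda$. For a slope $s$, put $\Lambda_s=\{v\in\Lambda: v(s)\text{ is even}\}$. If $d$ is odd, multiplication by a central character shows that the sets are also invariant under $\Lambda_\lambda$.

For elementary $M$, put $B=\{v\in A:\Delta(e^{2\pi i\theta})=0\}$. Over a point of $A\setminus B$, the Zariski tangent space at an abelian representation consists of abelian deformations. Such a representation is therefore not a limit of irreducibles (compare [Kl] and [LPZ, Lemma 3.1]). So $I\cup B$ is closed.

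For a trefoil exterior with fiber slope $f=6\mu+\lambda$, the set $I$ is the orbit of the arc $\{v(f)=1,\ \frac16<\theta<\frac56\}$ [Kl]. On this arc $v(s)$ takes an even integer value whenever $|s\cdot f|\ge2$. So an $SU(2)$-abelian filling has

$$s=6\mu+\lambda\quad\text{or}\quad s=(6q\pm1)\mu+q\lambda.\tag{3.1}$$

Finally, if $M_1\cup_TM_2$ is $SU(2)$-abelian, then

$$I_1\cap X_2=X_1\cap I_2=\emptyset.\tag{3.2}$$

In particular, $M_1(\lambda_2)$ and $M_2(\lambda_1)$ are $SU(2)$-abelian. Their characters extend over $M_1\cup M_2$, so their first homology groups are isomorphic to subquotients of $H_1(M_1\cup M_2)$.

### 3.2. Essential curves in the pillowcase

A *loop of slope $f$* is an embedded closed curve $\gamma\subset V/2\Lambda$ that is disjoint from $-\gamma$ and homologous to a circle $\{v(f)=\text{const}\}$. It is *balanced* if it lies in the annulus $\{0<v(f)<1\}$ and bisects its area. It is *clean* for an elementary $M$ if it misses $I\cup B$ and meets $A$ transversely in $|f\cdot\lambda|$ points. We smooth corners of loops without comment.

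The next two propositions are proved in Section 5.1.

**Proposition 3.1.** *Let $\gamma$ be a balanced loop of slope $f$. If $M$ is a knot manifold, then $\gamma$ meets $X$. If $M$ is elementary, $f\neq\lambda$ and $\gamma$ is clean, then $K_f$ is Floer simple.*

**Proposition 3.2.** *Let $Z=M_1\cup_TM_2$ be $SU(2)$-abelian with small first homology and $d_1=d_2=1$. Let $\gamma$ be a loop of slope $f$, and assume one of the following:*

*(a) $M_2$ is a solid torus and $\gamma$ misses $X_1$;*

*(b) $Z$ is nondegenerate, both $M_i$ are elementary, and $\gamma$ is clean for both and misses $A_1\cap A_2$.*

*Let $Z^j$ be obtained by changing the gluing by $j$ Dehn twists along $f$, in the direction for which*

$$|H_1(Z^j)|=|G_1||G_2|\big(|\lambda_1\cdot\lambda_2|+j\,|f\cdot\lambda_1||f\cdot\lambda_2|\big)\qquad(j\ge0).$$

*Then the curve $f\subset T$ is a Floer simple knot in $Z^j$ for every odd $j>0$.*

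Our first application extends the essential curves of [Z], [LPZ] and [GSZ] to other fillings.

**Theorem 3.3.** *Let $M$ be a knot manifold with $d=1$ that has an $SU(2)$-abelian filling with small first homology. Then $X$ contains a path from $\{y=0\}$ to $\{y=2\}$.*

*Proof.* Suppose not, and cut $V/2\Lambda$ along $A$ to obtain an annulus. The components of $X$ containing its two boundary circles are distinct, and $-1$ exchanges them. The boundary of a thin regular neighborhood of one of them contains a loop of slope $\lambda$ that misses $X$.

By Proposition 3.2(a), the curve $\lambda\subset T$ is Floer simple in $Z^1$. It is nullhomologous, so it bounds a disk. But its exterior is the union of $M$ and a solid torus along an annulus that is $\pi_1$-injective in both. Its Seifert longitude is parallel to the core of this annulus, and is therefore nontrivial in the exterior. This is a contradiction. ∎

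### 3.3. Squares

Let $M$ be a knot manifold with $d=1$, and let $M(s)$ be $SU(2)$-abelian with small first homology. After choosing signs and $\mu$, write $s=p\mu+q\lambda$ with $0\le q\le p/2$. Define $0\le a\le p/2$ by $aq\equiv\pm1\pmod p$. We use $x=v(s)=p\theta+qy$ as horizontal coordinate and $y$ as vertical coordinate. Then

$$\Lambda=\{(x,y)\in\mathbb Z^2:x\equiv qy\bmod p\}.$$

Put $\Lambda_0=\Lambda_\lambda+\Lambda_s$. This is $\Lambda$ for odd $p$ and $\Lambda_\lambda$ for even $p$. Write $\hat X=X+\Lambda_0$, and similarly for the other sets.

The $\Lambda_0$-translates of the two axes cut $V$ into *squares*, of side 1 for odd $p$ and side 2 for even $p$. Modulo $\Lambda_0$ there are $N$ squares, where $N=p$ or $p/2$ respectively. Each row and each column runs cyclically through all $N$ of them. The set $\hat I$ misses the vertical grid lines.

We say that $M$ *crosses* a square if $\hat X$ contains a path in it from bottom to top. By Theorem 3.3, $M$ crosses at least one square, and at least two if $p\ge3$ is odd.

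Call $(M,s)$ *regular* if $M$ is elementary and $M(s)$ is nondegenerate. By Lemma 2.3, this holds for every homology solid torus. In the regular case no grid vertex lies in $\hat B$, so the closed set $\hat I\cup\hat B$ misses the vertical lines.

Suppose that $(M,s)$ is regular and a square $Q$ is not crossed. Take a thin regular neighborhood of the component of $\hat X\cap Q$ containing the bottom side. Its frontier contains an arc from the left side to the right side that misses $\hat X$. We call this arc a *rung following the bottom side*. Rungs following the top side are defined likewise, and the two kinds are disjoint.

Now let $Y=M_1\cup_TM_2$ be an $SU(2)$-abelian union of knot manifolds with $d_1=d_2=1$ and small first homology. The pairs $(M_1,\lambda_2)$ and $(M_2,\lambda_1)$ have the same squares, with the roles of $x,y$ and of $a,q$ exchanged. In the coordinates of the first pair, $M_2$ crosses squares horizontally and has vertical rungs. Since $\Lambda_{\lambda_i}$ preserves $X_i$ and $I_i$, equation (3.2) also holds with hats.

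**Lemma 3.4.** *If $(M_2,\lambda_1)$ is regular, then no square is crossed by both $M_1$ and $M_2$.*

*Proof.* A minimal crossing path for $M_2$ lies in $\hat I_2\cup\hat B_2$, so it misses the horizontal grid lines. It would therefore meet a crossing path for $M_1$ at a point of $\hat I_1\cap\hat X_2$. ∎

**Lemma 3.5.** *Suppose that both pairs are regular and $p\ge3$ is odd. Then $a\ge2$, and the polynomials $P_c$ of $M_1$ are $a$-positive.*

*Proof.* After reflecting $x$, assume $(1,a)\in\Lambda$. The slope $f=(\lambda_1-a\lambda_2)/p$ has $|f\cdot\lambda_1|=a$ and $|f\cdot\lambda_2|=1$. Put $u=v(f)=(y-ax)/p$.

Let $R_k$ be the point reflection in $(0,\frac p2)+\frac k2(1,a)$. It preserves both $\hat X_i$ and sends $u$ to $1-u$. For $0\le j\le a$, let $Q_j$ be the square with center $(\frac12,\frac p2+j)$. Since $2a+1\le p$, these squares lie in $\{0<u<1\}$, except possibly for their vertices.

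Suppose first that $M_1$ crosses every $Q_j$. Then each $Q_j$ has a rung $r_j$ for $M_2$. The arcs

$$r_0,\dots,r_{a-1},\quad R_1r_0,\quad R_2r_{a-1},\dots,R_2r_1$$

lie in $2a$ consecutive rows. Join them and their translates by multiples of $(2,2a)$ along the horizontal grid lines. Each rung occurs once together with one reflection of it, so $\int(u-\frac12)\,dy=0$ and the resulting loop is balanced. It meets each vertical grid line once and is clean for $M_2$. By Propositions 3.1 and 2.1(4), the core of $M_2(f)$ bounds a disk. This contradicts incompressibility.

Hence some $Q_j$ has a rung $r$ for $M_1$. Join $r$, $R_2r$ and their translates by multiples of $(2,2a)$ along the vertical grid lines. Now $\int(u-\frac12)\,dx=0$, and we obtain a balanced loop that is clean for $M_1$. So the core of $M_1(f)$ is Floer simple, and Lemma 2.2 applies. If $a=1$, this core would bound a disk. ∎

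### 3.4. Flux

Let $(M,s)$ be as in Section 3.3, with $M$ a homology solid torus of genus $g$. Put $\alpha=\frac12\Delta''(1)$. Through $e^{2\pi i\theta}$, the $N$ horizontal edges correspond to the arcs between consecutive $N$-th roots of unity. We may thus speak of the roots of $\Delta$ on an edge, counted with multiplicity.

The following is a version of the Casson–Lin count of Lin and Herald [L, H]. We prove it in Section 5.2.

**Proposition 3.6.** *There is an integer-valued function $F$ on the $N$ squares such that:*

1. *$F(-Q)=F(Q)$, and $M$ crosses $Q$ whenever $F(Q)\ne0$;*
2. *across a horizontal edge containing $r$ roots, $F$ jumps by an integer $J$ with $|J|\le r$ and $J\equiv r\pmod2$;*
3. *$\sum F=4\alpha$ if $p$ is odd, and $\sum F=2\alpha$ if $p$ is even.*

Suppose that $F$ has a zero. A *run* is a maximal string of vertically consecutive squares on which $F\ne0$. Let $m$ be the greatest length of a run.

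The components of the sets $\{\pm F\ge j\}$, $j\ge1$, express $F$ as a signed sum of indicator functions of intervals. We call these intervals *layers*. Exactly $|J|$ layers end at each edge, so there are at most $g$ layers. Each lies in a run, and hence

$$\sum F\le mg.\tag{3.3}$$

**Lemma 3.7.** *Suppose that $p$ is even and some square is not crossed. Then either $p=6$ and two squares are crossed, or $F$ is nonzero on at least four squares. If it is nonzero on exactly four, they form a run. In particular, $p\ne4,8$.*

*Proof.* Take a rung $r$ and a vector $w=(2,2n)\in2\Lambda$ with $n>0$. Join the arcs $r+kw$ by nearly vertical segments close to the vertical grid lines. In each column the $2\Lambda$-translates of $\pm r$ are pairwise disjoint, and translation by $w$ preserves their order. So the segments can be chosen to give a loop, of a slope $f$ with $|f\cdot s|=1$.

This loop satisfies Proposition 3.2(b) for $Z=M(s)$. The curve $f$ is isotopic to the core of the filling $Z^1$, so Lemma 2.2 and (2.1) apply to $\Delta$.

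If $g=1$, then $p=6$ by (3.1), and $F$ has a single layer of length two. If $g\ge2$, then (3.3) gives $m\ge4-2/g\geq3$. Equality $m=3$ forces $g=2$, $\Delta\doteq\Phi_{10}$ and two layers of length three. (Here $\Phi_k$ is the cyclotomic polynomial.) Since $N\ge4$, the roots of $\Phi_{10}$ lie on distinct edges. So the two layers are distinct runs, and cover six squares. ∎

## 4. Main result

### 4.1. Two homology solid tori

**Proposition 4.1.** *A union of two homology solid tori with small first homology is not $SU(2)$-abelian.*

*Proof.* Suppose that it is. By Theorem 3.3 and Lemma 3.4, we have $p\ge4$, each side has an uncrossed square, and the two flux functions have disjoint supports.

Let $p$ be even. By Lemma 3.7, $p=6$ would require four squares out of three. So $p=16$, and each support is a run of length four. But $-1$ acts on the cycle of eight squares as a reflection fixing the square centered at $(q,1)$. An invariant run therefore has odd length, a contradiction.

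From now on $p$ is odd, and Lemma 3.5 applies to both sides. For either side, number the horizontal edges of a column by their *heights* in $\mathbb Z/p$, giving height 0 to the edge containing $\theta=\frac12$. Squares then have half-integer heights, and $F$ is an even function. A step to the right changes the height by $\pm a$. The edge of height $h$ is centered at $\theta=\frac12-qh/p$. So a pair of roots $e^{\pm2\pi i\theta}$, with $0<\theta<\frac12$, has heights

$$\pm a\,e(\theta),\qquad e(\theta)=\text{the integer nearest to }p(\tfrac12-\theta).$$

We record the representative in $[0,p/2]$. By (2.1) and (3.3),

$$m\ge4\alpha/g\ge8-4/g.\tag{4.1}$$

Since $\Delta$ is $a$-positive, there is a symmetric set of $a$ numbers $n_j\in\frac{a-1}2+\mathbb Z$, distinct modulo $a$, with

$$\Delta(e^{i\phi})\frac{\sin(a\phi/2)}{\sin(\phi/2)}=\sum_je^{in_j\phi},\qquad g=\max n_j-\frac{a-1}2,\qquad 2a\alpha=\sum_j n_j^2-\frac{a(a^2-1)}{12}.\tag{4.2}$$

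*Step 1: the polynomial $\Phi_{10}$.* Let $p\ge13$ and $\Delta\doteq\Phi_{10}$, with root heights $h<h'$. Summation by parts gives $12=\sum F\equiv\pm2h\pm2h'\pmod p$. Equivalently, $6q\equiv\pm e(\frac1{10})\pm e(\frac3{10})$. The solutions with $q\ge2$ are listed below. In each case the congruence determines the jumps, and hence $F$.

| $(p,q)$ | $(h,h')$ | $m$ |
|---|---|---|
| (13,4), (17,5), (19,2), (23,7), (29,3), (31,3) | (2,4) | 8 |
| (13,3) | (1,6) | 11 |
| (23,10) | (6,11) | 11 |
| (17,4) | (5,6) | 7 |
| (19,7) | (6,7) | 7 |

In Steps 2 and 3, assume that neither side is a trefoil exterior. Then both have $g\ge2$ and $m\ge6$, so $p\ge13$. Let $m'$ be the greatest run length of the other side. Disjointness of the supports implies that

$$\{0,q,\dots,(m-1)q\}\text{ misses }m'\text{ consecutive residues modulo }p.\tag{4.3}$$

*Step 2: both sides have $m\ge8$.* If $m\le7$, then (2.1) and (4.1) leave three polynomials: $\Phi_{10}$, $\Phi_6\Phi_{12}$ and $\Phi_{10}\Phi_{12}$.

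For $\Phi_{10}$, Step 1 gives $(p,q)=(17,4)$ or $(19,7)$. Then (4.3) gives $m'\le4$, which is impossible.

For $\Phi_6\Phi_{12}$, we have $4\alpha=20$, so the layers have lengths 7, 7, 6. The roots lie on distinct edges, so these are three separate runs, and $p\ge20+6$. By symmetry, one root has height 3 and the other two heights differ by 7. The values of $e$ are $(12,10,2)$ for $p=29$ and $(13,10,3)$ for $p=31$. With $a\geq2$, if one height is 3, the other two are $(11,14)$, $(8,11)$ or $(12,14)$ for $p=29$, and $(4,7)$ or $(12,15)$ for $p=31$. No pair differs by 7.

For $\Phi_{10}\Phi_{12}$, there are four layers of length 7. They cannot be disjoint, since $28+6>31$, so two roots share an edge. Only $\theta=\frac1{12}$ and $\frac1{10}$, and their negatives, can do so. Hence there are three runs, $p\geq27$, and the shared edge forces $p=29$, where $e=(12,12,6,2)$. The doubled run is symmetric, so it ends at height 11. Thus $a=13$, and the other heights are 9 and 3. These do not differ by 7.

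*Step 3: long runs.* Inspecting $0,q,\dots,7q$ modulo each $p$ shows that (4.3) allows $m,m'\ge8$ in only two situations. Either one side has $a=3$ and $p=31$, or one side has $a=2$ and $p\ge23$. We work with that side. Its flux vanishes on eight squares whose heights form a progression with difference $a$.

If $a=3$, the long run has length 8 or 9 and is the only run longer than two. It is therefore symmetric, and ends at height 4 or 11. In (4.2) the exponents are $0,\pm n$, so $4\alpha/g=4(n+1)/3\le9$ and $n\in\{4,5\}$. The root heights are $\{1,8,9\}$ and $\{2,3,8,10\}$ respectively. Neither set contains 4 or 11.

If $a=2$, then $\Delta\doteq(t^n+1)/(t+1)$ with $n=2g+1$, and $4\alpha=2g(g+1)$. Hence $2(g+1)\le m\le p-15\le16$. Step 1 excludes $g=2$, so $7\le n\le p-16$. The $2g$ roots have distinct heights, at distance less than 1 from the points $jp/n$ with $j\not\equiv0\pmod n$.

The eight zeros of $F$ enclose 14 consecutive edges, in seven adjacent pairs. Each pair contains an even number of roots. Together the pairs contain at least $\lfloor13n/p\rfloor-1\ge1$ roots. So two roots have adjacent heights and bound a layer of length one. This forces $p<3n$, and so $5\le g\le7$. Every layer of length greater than one lies in the remaining interval of at most 16 squares, and all endpoints are distinct. Therefore

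$$2g(g+1)\le1+(g-1)(18-g),$$

which fails for $g=5,6,7$.

*Step 4: one side is a trefoil exterior.* We work with the other side. By (3.1), it has $p=6a\pm1$ with $2\le a\le5$, and $q\equiv\pm6\pmod p$. By (3.1) again it is not a trefoil exterior, so $g\ge2$.

The trefoil has a single symmetric run of length four. So $F$ vanishes at heights $c\pm\frac a2$ and $c\pm\frac{3a}2$, where $c\in\{0,\frac p2\}$. The remaining squares form three intervals of length $a-1$ and one symmetric interval of length $L=p-3a-1$. In particular,

$$4\alpha\le Lg.\tag{4.4}$$

If $a=2$, then (4.1) forces $p=13$, $q=6$ and $\Delta\doteq\Phi_{10}$. Step 1 excludes this.

For $a\ge3$, we assign a weight to each conjugate pair of roots on the unit circle. Consider the two edges of the long interval at distance $w/2$ from its center, where $w\in\{L,L-2,\dots\}$. They are centered at $\theta=\frac12\pm3w/p$. By summation by parts, a pair of roots on them contributes at most $w$ to $\sum F$. The short intervals contribute at most $a-1$ per pair of roots. Give the former pairs weight $\max(w,a-1)$, and the latter weight $a-1$. Then

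$$4\alpha\le W,\tag{4.5}$$

where $W$ is the total weight. The weights exceeding $a-1$ are as follows, with $\phi=360\,\theta$ in degrees.

| $p$ | $a$ | weight: range of $\phi$ |
|---|---|---|
| 17 | 3 | 7: (84.7, 105.9); 5: (127.1, 148.2); 3: (0, 21.2) |
| 19 | 3 | 9: (18.9, 37.9); 7: (132.6, 151.6); 5: (94.7, 113.7); 3: (0, 18.9) |
| 23 | 4 | 10: (62.6, 78.3); 8: (156.5, 172.2); 6: (93.9, 109.6); 4: (0, 15.7) |
| 29 | 5 | 13: (49.7, 62.1); 11: (124.1, 136.6); 9: (149.0, 161.4); 7: (74.5, 86.9); 5: (0, 12.4) |
| 31 | 5 | 15: (11.6, 23.2); 13: (81.3, 92.9); 11: (151.0, 162.6); 9: (127.7, 139.4); 7: (58.1, 69.7); 5: (0, 11.6) |

We describe $\Delta$ by the positive exponents in (4.2). For $a=3,4$, inequality (4.4) leaves only the polynomials in the table below. For $a=5$, with exponents $n_1>n_2$, it reads $4(n_1^2+n_2^2-5)\le75(n_1-2)$. This gives $n_1\le16$, and $n_2\le n_1/2$ when $n_1\geq13$.

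We claim that, for $a=5$, no edge contains three roots. Put $r=n_2/n_1$ and $u=n_1\phi$, so that (4.2) becomes $\psi(u)=1+2\cos u+2\cos ru$. The real part of $\psi$ is positive on the lines $\operatorname{Re}u\in2\pi\mathbb Z$. By the argument principle, each strip between consecutive lines contains exactly two zeros, and so either zero or two real zeros.

Every real zero has $\cos u\le\frac12$. Between the two real zeros of a strip (or at a double zero) there is a critical point with $\psi\le0$. There $|\sin u|=r|\sin ru|$, which forces $\cos u<0$. So this point lies within $\arcsin r$ of the middle of the strip. Three real zeros therefore span at least $240^\circ-\arcsin r$. In our range this exceeds $360^\circ n_1/29$, which proves the claim.

Consequently $W$ is at most the sum of the first $g$ terms of

$$15,15,13,13,11,11,9,9,7,7,5,5,4,4,\dots$$

With (4.5), this excludes $(9,7)$, $(11,7)$ and all pairs with $n_1\ge12$.

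The table lists the remaining polynomials, with their roots $\phi\in(0^\circ,180^\circ)$ to the nearest degree. The bound on $W$ gives each root the largest weight within half a degree of the listed value, and holds for every relevant $p$.

| $a$ | exponents | roots | $W\le$ | $4\alpha$ |
|---|---|---|---|---|
| 3 | 4 | 30, 60, 150 | 18 | 20 |
| 3 | 5 | 24, 48, 96, 168 | 18 | 32 |
| 4 | 7/2, 3/2 | 36, 108 | 9 | 12 |
| 4 | 7/2, 5/2 | 30, 150 | 6 | 16 |
| 4 | 9/2, 3/2 | 30, 60, 150 | 9 | 20 |
| 4 | 9/2, 5/2 | 26, 77, 129 | 16 | 24 |
| 4 | 11/2, 1/2 | 30, 36, 108, 150 | 15 | 28 |
| 4 | 11/2, 7/2 | 20, 60, 100, 140 | 15 | 40 |
| 4 | 13/2, 1/2 | 26, 30, 77, 129, 150 | 22 | 40 |
| 4 | 15/2, 3/2 | 20, 30, 60, 100, 140, 150 | 21 | 56 |
| 4 | 15/2, 5/2 | 18, 36, 54, 108, 126, 162 | 26 | 60 |
| 5 | 4, 2 | 36, 108 | 8 | 12 |
| 5 | 4, 3 | 30, 150 | 13 | 16 |
| 5 | 6, 2 | 30, 36, 108, 150 | 21 | 28 |
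| 5 | 6, 3 | 24, 48, 96, 168 | 16 | 32 |
| 5 | 7, 1 | 85, 116, 163 | 28 | 36 |
| 5 | 7, 4 | 19, 43, 73, 117 | 27 | 48 |
| 5 | 7, 6 | 16, 39, 94, 130 | 32 | 64 |
| 5 | 8, 1 | 65, 103, 124, 172 | 23 | 48 |
| 5 | 8, 4 | 18, 36, 54, 108, 126, 162 | 42 | 60 |
| 5 | 8, 6 | 15, 36, 75, 105, 108, 165 | 35 | 76 |
| 5 | 9, 2 | 52, 87, 111, 133 | 35 | 64 |
| 5 | 9, 3 | 20, 24, 48, 96, 100, 140, 168 | 39 | 68 |
| 5 | 11, 2 | 44, 57, 93, 104, 122, 149 | 38 | 96 |
| 5 | 11, 3 | 41, 60, 88, 154, 170 | 39 | 100 |

Every row contradicts (4.5). ∎

### 4.2. Pieces with torsion

*Proof of Theorem 1.1.* Suppose that $Y$ is $SU(2)$-abelian. Passing to a toroidal prime summand, we may write $Y=M_1\cup_TM_2$ with both $M_i$ knot manifolds. Put $p=|\lambda_1\cdot\lambda_2|$. The Mayer–Vietoris sequence gives

$$|H_1(Y)|=p\,d_1d_2\,|G_1||G_2|.$$

Also, $G_i\cong H_1(M_i,T)$ is a quotient of $H_1(Y)$.

We use the following observation. Suppose two representations of the $\pi_1(M_i)$ have noncentral images and the same central restriction to $T$. After conjugating one of them, they glue to an irreducible representation. In particular, $2G_i=0$ for at least one $i$.

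*Case 1: some $d_i$ equals 2.* Say $d_2=2$. Smallness then gives $d_1\le2$. By [GSZ], there is a degree-one map from $M_2$ onto the twisted $I$-bundle over the Klein bottle that is a homeomorphism on the boundary and preserves the rational longitude. The target has group $\langle k,b\mid kbk^{-1}=b^{-1}\rangle$, with peripheral basis $h=k^2$ and $b=\lambda_2$. Send $k\mapsto\mathbf j$ and $b\mapsto e^{i\phi}$. This shows that every $v$ with $v(h)$ an odd integer extends over $M_2$ with noncentral image, and irreducibly if $v\notin\Lambda$.

If $d_1=2$, the same holds for $M_1$ and a slope $h'$. Some $v\in\Lambda$ is odd on both $h$ and $h'$, and the observation gives a contradiction. So $d_1=1$.

If $|h\cdot\lambda_1|\ge2$, then $A_1$ meets $I_2$. If $h=\pm\lambda_1$, then the path of Theorem 3.3 gives a point of $I_1\cap X_2$ on $\{y=1\}$. Hence we may take $\mu_1=h$ and $x=v(\lambda_2)=p\theta+y$. The observation, applied at $(\theta,y)=(1,0)$, shows that $M_1$ is elementary.

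Now $I_1\cup B_1$ misses $\{\theta\in\mathbb Z\}$, and $I_1$ misses $A_2=\{x\in\mathbb Z\}$. So a minimal path from Theorem 3.3 may be taken in $\{0<\theta<1,\ j\le x\le j+1\}$ for an integer $j$. Its two endpoints give $p>j$ and $j>1$. Thus $p\geq3$, and smallness forces $p=4$ and $G_1=0$. The square $[0,2]^2$ is not crossed by $M_1$, since its diagonal is $\{\theta=0\}$. This contradicts Lemma 3.7.

From now on no $d_i$ equals 2, so one side is elementary. Call it $M_2$. If both sides are elementary, arrange that $|G_2|\le|G_1|$.

*Case 2: $d_1\ge3$.* Since $d_1^2$ divides $|H_1(Y)|$, we have $d_1\in\{3,4\}$, $p=1$ and $G_2=0$. Use the coordinates $x=v(\lambda_2)$ and $y=v(\lambda_1)$. By Propositions 3.1 and 2.1(4), no balanced loop of slope $\lambda_1$ is clean for $M_2$. As $\Delta_2(1)=1$, the polynomial $\Delta_2$ has no roots of order 2 or 3.

If $d_1=4$, the line $\{y=\frac12\}\subset A_1$ is such a clean loop. So $d_1=3$, and $\hat I_2\cup\hat B_2$ misses $\{3y\in\mathbb Z\}$, where hats denote saturation by $\Lambda$. Consider the rectangle $[0,1]\times[\frac13,\frac23]$.

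Suppose that $\hat X_2$ contains an arc across it from left to right. Join this arc to its reflection in $(1,\frac12)$ by vertical segments. This gives a balanced loop in $\hat X_2\cap\{\frac13<y<\frac23\}$. That set misses $X_1$, contradicting Proposition 3.1.

Otherwise, some arc $r$ from the bottom to the top of the rectangle misses $\hat X_2$. Go up $r$, along $y=\frac23$, down $r+(1,0)$, and along $y=\frac13$ to $r+(2,0)$. This is a balanced loop that is clean for $M_2$, again a contradiction.

*Case 3: $d_1=d_2=1$.* Now $H_1(Y)=G_1\oplus G_2\oplus\mathbb Z/p$. By Lemma 2.3 and our choice of $M_2$, the pair $(M_2,\lambda_1)$ is regular. Theorem 3.3 and Lemma 3.4 give $p\ge4$. By Proposition 4.1, we may assume $G_1\ne0$.

Suppose $G_2=0$. Smallness gives $p\in\{4,5,7,8\}$, and Lemma 3.7 applied to $M_2$ excludes 4 and 8. For $p=5,7$ we have $G_1=\mathbb Z/2$, so Lemma 3.5 applies to both sides. Since $M_1$ crosses two squares, the runs of $M_2$ have length at most five. By (4.1), $M_2$ is a trefoil exterior. Then (3.1) gives $q=a=1$, contradicting Lemma 3.5.

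The remaining possibility is $G_1=G_2=\mathbb Z/2$ and $p=4$. Here $Y$ is nondegenerate and both pairs are regular. The two squares are $Q=[0,2]^2$ and $Q'=[2,4]\times[0,2]$, and each side crosses exactly one. Exchanging the sides if necessary, assume that $M_1$ crosses $Q$.

Take a rung for $M_2$ following the right side of $Q$, and a rung for $M_1$ following the top of $Q'$. They lie close to $X_2$ and $X_1$ respectively, so both miss $I_1\cup B_1\cup I_2\cup B_2$. Join their ends, passing just below $(2,2)$ and just to the left of $(4,2)$. Since $(2,2)\in2\Lambda$, this gives a closed curve. Its negative follows the left side of $Q$ and avoids $Q'$, so it is a loop. It meets each $A_i$ once, so its slope $f$ has $|f\cdot\lambda_i|=1$.

Apply Proposition 3.2(b) to $M_1(\lambda_2)$ and to $M_2(\lambda_1)$. By Lemma 2.2, each $M_i$ has a polynomial $P^{(i)}$ among its $P_c$ that has positive degree and the form (2.1).

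Now apply Proposition 3.2(b) to $Y$. The exterior of $f\subset T$ is the exterior of the connected sum of the cores of the $M_i(f)$, as in [RR]. Hence $P^{(1)}P^{(2)}$ is $n$-positive for every odd $n\ge5$. An $n$-positive polynomial of degree $g$ has $n\ne2g-1$, so this product has degree two and equals $(t-1+t^{-1})^2$. That polynomial is not of the form (2.1). This final contradiction proves the theorem. ∎

## 5. Holonomy perturbations and the Casson count

### 5.1. Holonomy perturbations

The groups $I^\#(Z)$ and $I^\#(Z,K)$ are Morse homologies of Chern–Simons functionals [KM2]. The critical sets are $\operatorname{Hom}(\pi_1Z,SU(2))$ and the space of representations of the knot exterior with traceless meridian. The groups are unchanged by holonomy perturbations, which need not be small (see [LPZ, Section 4]).

Suppose that every perturbed solution is conjugate to a diagonal one and is nondegenerate. The critical set is then a Morse–Bott union of points and two-spheres. As in [BS1, Section 4], the dimension of the Floer group is at most the total Betti number of this set. That is the number of diagonal solutions.

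A *shear* of $V/2\Lambda$ is the time-one flow of a Hamiltonian that is an even function of $v(l)$, for a slope $l$. Every composition $\psi$ of shears is realized by a holonomy perturbation in a collar of $T$ ([BD], [Z], [LPZ, Section 4.3]). The perturbed solutions are pairs of solutions on the two sides whose boundary values are related by $\psi$. The kernel of the Hessian is computed by linearizing this matching problem (compare [HK]). At a point of $\Lambda$, the linearized matching map is $D\psi\otimes\mathrm{id}$ on $V\otimes\mathfrak{su}(2)$.

We need a $C^1$ version of Zentner's approximation theorem [Z]. Call a diffeomorphism of $V/2\Lambda$ *odd* if it commutes with $-1$.

**Lemma 5.1.** *An odd area-preserving diffeomorphism that is isotopic to the identity through odd diffeomorphisms is a $C^1$-limit of compositions of shears.*

*Proof.* By Moser's argument, the isotopy may be taken area-preserving. Its generating closed one-forms are invariant under $-1$, so they are differentials of even functions $H_t$. Approximate $H_t$ in $C^2$ by finite Fourier cosine series that are piecewise constant in $t$. The flows converge in $C^1$. Each cosine term generates shears, and the Lie–Trotter product formula for a finite sum of smooth vector fields converges in $C^1$. ∎

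Suppose that the matching problem for a limit map has only abelian nondegenerate solutions. Then so does the problem for any sufficiently good $C^1$-approximation, with the same number of diagonal solutions. Indeed, the old solutions persist, by transversality or because their boundary values lie in $\Lambda$. Any additional solutions would accumulate at an old one, by compactness. Their rescaled differences from the persisting solutions would then converge to a nontrivial solution of the linearized problem.

*Proof of Proposition 3.1.* Since $\gamma$ bisects the annulus $\{0<v(f)<1\}$, a compactly supported area-preserving isotopy of the annulus carries its core to $\gamma$. Extend it to an odd isotopy of $V/2\Lambda$. The resulting matching problem for $I^\#(M(f),K_f)$ asks for the representations of $\pi_1(M)$ with boundary value in $\pm\gamma$. We apply Lemma 5.1 to this problem.

If $\gamma$ misses $X$, there are no solutions, which contradicts Proposition 2.1(2) and (3).

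If $\gamma$ is clean, all solutions are abelian, and $2|G||f\cdot\lambda|=2|H_1(M(f))|$ of them are diagonal. They are nondegenerate in the diagonal direction by transversality, and in the off-diagonal directions because $\gamma$ misses $B\cup\Lambda$. Proposition 2.1(2) completes the proof. ∎

**Lemma 5.2.** *Let $Z=M(s)$ be $SU(2)$-abelian with small first homology. There are arbitrarily small holonomy perturbations, supported in the interior of $M$, whose solutions on $Z$ are exactly the flat connections and are all nondegenerate.*

*Proof.* Choose based loops in $M$ generating $\pi_1(Z)$, with holonomies $g_i$. The function $\sum_{i,j}(2-\operatorname{tr}[g_i,g_j])$ vanishes to second order at abelian representations. Its Hessian is positive definite on $H^1(Z;\mathbb C_\chi)$ for $\chi\ne1$, because a cocycle that vanishes on these commutators is a coboundary.

Multiply this function by a conjugation-invariant function of the $g_i$ that equals $\pm1$ near each of the finitely many flat classes. Let $\eta$ be the associated holonomy perturbation. For small $\epsilon>0$, the critical points of $CS+\epsilon\eta$ lie near flat connections. Nothing changes near the nondegenerate ones.

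Near a degenerate one, Lemma 2.3 gives a Kuranishi model on $\mathbb C$. By circle invariance, it is a function $\kappa(\epsilon,r)$ of $r=|z|^2$. Since $Z$ is $SU(2)$-abelian, $\partial_r\kappa(0,r)$ is nonzero, and so of constant sign, for small $r>0$. The number $\partial_\epsilon\partial_r\kappa(0,0)$ is given by the Hessian of $\eta$, and we choose it to have the same sign. Then $\partial_r\kappa(\epsilon,r)\ne0$ for all small $\epsilon>0$ and $r\ge0$. ∎

*Proof of Proposition 3.2.* In case (a), first apply Lemma 5.2, with a perturbation so small that the perturbed image of $M_1$ still misses a neighborhood of $\gamma$.

Let $\varphi$ be an odd area-preserving map that twists $k$ times in a thin annulus about each of $\pm\gamma$. Essential simple closed curves in the four-punctured sphere are classified by their slopes. So, for the appropriate direction of twisting, $\varphi$ is isotopic through odd maps to the linear map induced by $2k$ Dehn twists along $f$. By Lemma 5.1, the matching problem for $\varphi$ bounds $\dim I^\#(Z^{2k})$.

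Outside the annuli, the solutions are those of $Z$. In case (a) there are no others, and $f=\lambda_1$. In case (b), each $X_i$ meets each annulus in $|f\cdot\lambda_i|$ disjoint spanning arcs of $A_i\setminus(I_i\cup B_i)$. Twisting creates $2k|f\cdot\lambda_1||f\cdot\lambda_2|$ transverse intersections. Each carries $|G_1||G_2|$ nondegenerate diagonal solutions.

In both cases $\dim I^\#(Z^{2k})\le|H_1(Z^{2k})|$. The manifolds $Z^{j\pm1}$ are the $\pm1$ surgeries, in some order, on $f\subset Z^j$ with its surface framing. For odd $j$, Proposition 2.1(1) and (2) therefore give

$$2\dim KHI(Z^j,f)\le|H_1(Z^{j-1})|+|H_1(Z^{j+1})|=2|H_1(Z^j)|.\qquad∎$$

### 5.2. The Casson count

*Proof of Proposition 3.6.* Write $M=C\cup_\Sigma H$, where $C$ is $T\times[0,1]$ with $k\geq1$ one-handles attached and $H$ is a handlebody. Let $\mathcal R$ be the oriented $6k$-manifold of irreducible characters of $\Sigma$. Let $\mathcal H\subset\mathcal R$ be the oriented $3k$-dimensional submanifold of characters that extend over $H$.

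Since $\pi_1(C)=\pi_1(T)*F_k$, a point of $V\times SU(2)^k$ defines a representation of $\pi_1(C)$. Let $\gamma$ be a path in $V\setminus B$ that is closed or has its endpoints outside $I$. Take the irreducible part of $\gamma\times SU(2)^k$ and divide by conjugation by $U(1)$. This is an oriented $3k$-manifold mapping to $\mathcal R$, and the preimage of $\mathcal H$ is a compact subset of its interior. Let $\langle\gamma\rangle$ be the intersection number with $\mathcal H$. It is additive and homotopy invariant, and it vanishes if $\gamma$ misses $I$.

*Symmetries.* Multiplication by a central character preserves all the orientations, so $\langle\gamma\rangle$ is invariant under $\Lambda_\lambda$. Conjugation by $\mathbf j$ covers $v\mapsto-v$ and reverses the circle action. So replacing $\gamma$ by its pointwise negative changes the sign of $\langle\gamma\rangle$.

*The total count.* Use the coordinates $(\theta,y)$, and note that $\Lambda_\lambda$ misses $I\cup B$. Let $\ell_n$ be the segment from $(0,0)$ to $(-2n,2)$. The manifold over $\ell_n$ maps with degree $\pm2$ onto the irreducible characters of the handlebody obtained by filling $C$ along $\mu+n\lambda$. So $|\langle\ell_n\rangle|$ is four times the absolute value of the Casson invariant of $M(\mu+n\lambda)$.

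Let $\gamma_0$ run from $(0,0)$ to $(1,0)$ through $\{0<y<2\}$. Homotopy gives $\langle\ell_n\rangle=\langle\ell_0\rangle-2n\langle\gamma_0\rangle$. By Casson's surgery formula [AM], the Casson invariant is affine in $n$ with slope $\pm\alpha$. Letting $n\to\infty$ gives $\langle\gamma_0\rangle=\pm2\alpha$.

*The local count.* Let $\gamma$ be a small circle about a point of $B$ corresponding to a root of multiplicity $r$. We claim that $|\langle\gamma\rangle|\le r$ and $\langle\gamma\rangle\equiv r\pmod2$.

Let $\rho_0$ be the diagonal representation over this point, with $\theta=\theta_0$ and $\chi=\rho_0^2$. Choose standard generators $g_0,h_0,\dots,g_k,h_k$ of $\pi_1(\Sigma)$, with the $h_i$ trivial in $H$ and $\chi(g_0)\ne1$. Write elements near $U(1)$ as $\exp(\zeta\mathbf j)e^{i\xi}$, with off-diagonal part $\zeta\in\mathbb C$ and diagonal part $\xi\in\mathbb R$.

Near $\rho_0$, conjugate so that $g_0$ is diagonal. Let $\beta\in\mathbb R^{k+1}$ consist of the diagonal parts of the $h_i$. Let $u,w\in\mathbb C^k$ consist of the off-diagonal parts of the $g_i$ and $h_i$ with $i\ge1$. The off-diagonal part of the surface relation determines that of $h_0$, and $\mathcal H=\{\beta=w=0\}$.

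The diagonal part of the relation is one real equation. Its leading term in $(u,w)$ is the nondegenerate Hermitian intersection form on $H^1(\Sigma;\mathbb C_\chi)$. After a linear substitution for $u$, this form is $\operatorname{Im}\langle u,w\rangle$ along $\beta=0$. Thus $\mathcal R$ is locally a hypersurface, cooriented along $\mathcal H$ by the variation $\delta w=iu$. Up to an overall sign, intersections with $\mathcal H$ are therefore counted by the zeros of $(\beta,\,w+i\sigma u)$, where $\sigma$ is an extra real variable near 0.

Let $z\in\mathbb C^k$ be the off-diagonal coordinate on $SU(2)^k$. Over the disk bounded by $\gamma$, the preimage of $\mathcal H$ is compact away from $\rho_0$. So $\pm\langle\gamma\rangle$ is the count on a small hypersurface $\{|z|=\delta\}$ near $\rho_0$. Since $b_1(M)=1$, the equation $\beta=0$ is regular and determines the diagonal variables in terms of $(\theta,z)$. Then

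$$(u,w)=(U(\theta)z,\,S(\theta)z)+O(|z|^3).$$

Here $(U,S)$ is the injective restriction map from the twisted first cohomology of $C$ to that of $\Sigma$. The surface relation shows that $U^*S$ is Hermitian. By the Mayer–Vietoris sequence, $\det S(\theta)$ is $\Delta(e^{2\pi i\theta})$ times a nonvanishing function.

For $\sigma\ne0$, the matrix $S+i\sigma U$ is invertible. As $\delta\to0$, our count becomes the count of zeros of $(S+i\sigma U)z$ with $[z]\in\mathbb{CP}^{k-1}$. This is the winding number of $\det(S+i\sigma U)$ about $(\theta_0,0)$.

After adding a real multiple of $w$ to $u$, we may assume that $U$ is invertible. The Hermitian matrix $SU^{-1}$ has real analytic eigenvalues $\kappa_j(\theta)$, whose orders of vanishing at $\theta_0$ add up to $r$. The factor $\kappa_j+i\sigma$ has winding number $\pm1$ if its order is odd, and 0 otherwise. This proves the claim.

*The function $F$.* Return to the coordinates $(x,y)$, and let $\gamma_Q$ be the horizontal midline of $Q$, oriented to the right. Put

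$$F(Q)=\langle\gamma_Q\rangle\quad(p\text{ even}),\qquad F(Q)=\langle\gamma_Q\rangle+\langle\gamma_Q+(0,p)\rangle\quad(p\text{ odd}).$$

By the symmetries, $F$ is even and $\Lambda_0$-invariant. If $Q$ is not crossed, then $\gamma_Q$ is homotopic to a rung, so $F(Q)=0$. This gives (1).

The local count gives (2), because for odd $p$ exactly one of an edge and its translate by $(0,p)$ lies in $A$. Finally, the midlines of $N$ consecutive squares, together with two vertical segments, form a path homotopic to $\gamma_0$. This gives (3), after replacing $F$ by $-F$ if necessary. ∎

## 6. Sharpness

Motegi [M] glues two torus knot exteriors so that each meridian is identified with the Seifert fiber of the other side. The result is toroidal and $SU(2)$-abelian. Two trefoils give first homology of order 35 or 37, depending on their chiralities. So the bound in Theorem 1.1(1) is optimal.

The next example is a variant of this construction. It lies in the class of graph manifolds studied in [Ba], and we claim no novelty for it.

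**Proposition 6.1.** *There is a toroidal $SU(2)$-abelian manifold with first homology $\mathbb Z/20$.*

*Proof.* Glue a trefoil exterior, with fiber $\mu^6\lambda$, to the twisted $I$-bundle over the Klein bottle by $\mu=k^2$ and $\mu^5\lambda=b$. The torus is incompressible. The first homology is generated by $k$, subject to $b=10k$ and $2b=0$.

Let $\rho$ be an $SU(2)$-representation. If $\rho(\mu)$ is central, then $\rho$ is central on the trefoil group, which contains $b$. So $\rho$ is abelian.

Otherwise, the central element $k^2$ of the Klein bottle group has noncentral image. So $\rho$ is abelian on that group, and $\rho(b)=\pm1$. Then the central element $\mu^6\lambda=\mu b$ of the trefoil group has image $\pm\rho(\mu)$. Both groups therefore map into the circle containing $\rho(\mu)$. ∎

**Remark 6.2.** The orders 12, 15 and 18 remain open here. For $\mathbb Z/12$ and $\mathbb Z/15$, the character $\chi$ can have order 6 or 15, and the proof of Lemma 2.3 gives no bound on its degeneracy. For order 18, we have not been able to exclude a gluing with $d_1=3$ and $p=2$.
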